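# The asymptotics of representation growth of arithmetic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Γ be an arithmetic group in a simply connected, absolutely almost simple group over a number field, with finite congruence kernel. We prove that the number of irreducible representations of Γ of dimension at most $x$ is asymptotic to $Cx^\alpha(\log x)^{b-1}$, and we describe the singularity of the representation zeta function at α. For infinitely many $n$, the zeta function of $\mathrm{SL}_n(\mathbb Z)$ has no meromorphic continuation to α, and $b$ is not determined by the root system. This answers questions of Avni, Klopsch, Onn and Voll.

## 1. Introduction

Let $G\subset \mathrm{GL}_n$ be a connected, simply connected, absolutely almost simple group of dimension $d$ over a number field $k$. Let $\Gamma\subset G(k)$ be an infinite arithmetic or $S$-arithmetic subgroup with finite congruence kernel. An example is $\mathrm{SL}_n(\mathcal O_k)$ for $n\ge3$ [BMS]. Let $R_x(\Gamma)$ count the irreducible complex representations of dimension at most $x$, and let α be the abscissa of convergence of
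$$\zeta_\Gamma(s)=\sum_{\rho\in\operatorname{Irr}\Gamma}(\dim\rho)^{-s}.$$

### Previous results

Larsen and Lubotzky [LL] found an Euler product for $\zeta_\Gamma$ and proved $\alpha\ge1/15$. Each non-archimedean factor is virtually rational [Ja, SZ]. Avni [Av] proved that α is rational, and his work gives $R_x(\Gamma)=x^{\alpha+o(1)}$. Avni, Klopsch, Onn and Voll [AKOV2] proved that α depends only on the absolute root system. Both papers approximate the Euler factors up to multiplicative constants, which loses the power of $\log x$.

Asymptotic formulas and continuation past α were known only in types $A_1$ and $A_2$, where α is a pole [AKOV3, BV]. The discussion after [AKOV2, Theorem 1.1] poses the problem of finding finer asymptotics in general. It also asks whether $\zeta_\Gamma$ continues meromorphically and, if so, whether the order of the pole depends only on the root system.

### New results

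**Theorem A.** There is a nonempty finite sum $\beta(s)=\sum_i w_ir_i^{-s}$ with $w_i,r_i\in\mathbb Q_{>0}$, depending only on $k$ and $G$, such that $(s-\alpha)^{\beta(s)}\zeta_\Gamma(s)$ extends holomorphically to a neighbourhood of $\{\Re s\ge\alpha\}$ and is positive at α. Moreover, for some $C_\Gamma>0$,
$$R_x(\Gamma)\sim C_\Gamma\,x^\alpha(\log x)^{\beta(\alpha)-1}.$$
The function $\zeta_\Gamma$ is meromorphic at α if and only if $\beta(s)$ is a constant integer.

The proof rests on an exact formula for the Euler factors. Avni [Av, §1.3] suggested that such a formula should exist and proved one for approximations. Write $\zeta_{\mathfrak p}=\zeta_{G(\mathcal O_{\mathfrak p})}$, and let $\mathbb F_q$ be the residue field at $\mathfrak p$, of characteristic $p$.

**Theorem B.** For almost all $\mathfrak p$,
$$\zeta_{\mathfrak p}(s)=1+\sum_i |V_i(\mathbb F_q)|\,u_i(q)\,f_i(q)^{-s}\prod_j\bigl(1-q^{a_{ij}-b_{ij}s}\bigr)^{-1}.$$
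The data are finite in number and independent of $\mathfrak p$. The $V_i$ are ring formulas over $k$. The functions $u_i\in\mathbb Q(t)$ and $f_i\in\mathbb Q[t]$ have positive leading coefficients, and $\deg f_i\ge1$. The $a_{ij},b_{ij}$ are integers with $b_{ij}\ge1$.

**Theorem C.** For infinitely many $n$ the following hold.

1. For every number field $k$, the zeta function of $\mathrm{SL}_n(\mathcal O_k)$ has no meromorphic continuation to any neighbourhood of α.
2. The exponent $\beta(\alpha)$ is strictly larger for $\mathrm{SL}_n(\mathbb Z[e^{2\pi i/n}])$ than for $\mathrm{SL}_n(\mathbb Z)$.
3. The group $\mathrm{SL}_n(\mathbb C)^{\varphi(n)/2}$ contains irreducible lattices with $R_x(\Gamma_1)/R_x(\Gamma_2)\to\infty$.

Thus the Larsen–Lubotzky conjecture, that irreducible lattices in the same higher-rank group have the same α, cannot be strengthened to equal orders of growth. We do not compute α or $\beta(\alpha)$ numerically.

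### Method

We adapt Zhang's method for uniform radicals of $p$-adic definable groups [Zh]. One defines a radical by a single formula, builds a subgroup chain of bounded length, analyses it with Lie algebras in residue characteristic zero, and transfers the result to large $p$. We apply this to inertia groups of characters.

The combination of the orbit method, iterated Clifford theory and definable integrals comes from [Ja, Av, AKOV2]. Section 2 adapts Lusztig's reduction to Levi subgroups, using an enlarged action on Deligne–Lusztig varieties as in [BDR]. The use of Artin $L$-functions follows [dSG].

Throughout, $p$ is large unless stated otherwise. Bounds and implied constants may depend on $G$ and on a fixed real exponent σ, but not on $\mathfrak p$.

## 2. Finite reductive groups

Let $Q$ be a possibly disconnected reductive group over $\mathbb F_q$, with Frobenius $F$. Assume that $\dim Q$ and $[Q:Q^\circ]$ are bounded. Call a number *listed* if it is the value at $q$ of a member of a finite subset of $\mathbb Q[t]$ depending only on these bounds.

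**Proposition 2.1.** The function $\zeta_{Q^F}(s)$ is a sum of boundedly many terms $mf^{-s}$ with $m$ and $f$ listed.

We use the following facts about a connected reductive group $M$ [DL, GM].

* Each $\lambda\in\operatorname{Irr}M^F$ occurs in some $R_T^M(\theta)$. View θ as a character of the cocharacter lattice, using $T^F\cong Y(T)/(F-1)Y(T)$. Then $(T,\theta)$ is unique up to $M(\overline{\mathbb F}_q)$-conjugacy. We call any pair in this class a *label* of λ. Lusztig induction preserves labels.
* Lusztig induction is transitive and multiplies degrees, up to sign, by the $p'$-part of the index. It satisfies the Mackey formula for $q>2$ [BM], and so is independent of the parabolic subgroup.
* Distinct $R_T^M(\theta)$ are orthogonal and have bounded norm, and the regular character lies in their span. In particular, the character degrees of $M^F$ are listed.

*Proof of Proposition 2.1.* For a pair $(T,\theta)$, let $W=N_Q(T)/C_Q(T)$. Let $W_\theta$ be the stabilizer of θ as a character of $Y(T)$, and put
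$$S(T,\theta)=(T^{W_\theta})^\circ .$$
These tori are $F$-stable and lie in boundedly many $Q^F$-classes.

For such a torus $S$, put $L=C_Q(S)$ and $M=C_{Q^\circ}(S)=L^\circ$. A *datum* is a pair $(S,\lambda)$, where $\lambda\in\operatorname{Irr}M^F$ has labels satisfying $S(T,\theta)=S$. We note:

(∗) An element of $Q^F$ that fixes a datum $(S,\lambda)$ lies in $L$.

Indeed, after multiplication by an element of $M$ it fixes a label, and hence centralizes $S$.

**Step 1: the identity component.** For two data, the Mackey formula gives
$$\langle R_M^{Q^\circ}\lambda,R_{M'}^{Q^\circ}\lambda'\rangle=\sum_g\bigl\langle{}^*R^M_{M\cap{}^gM'}\lambda,\ {}^*R^{{}^gM'}_{M\cap{}^gM'}{}^g\lambda'\bigr\rangle .$$
The sum is over the rational double cosets for which $M\cap{}^gM'$ contains a maximal torus. A nonzero term gives a common label of λ and ${}^g\lambda'$. Hence $S={}^gS'$, and then $\lambda={}^g\lambda'$. By (∗), the sum is 1 for $Q^{\circ F}$-conjugate data and 0 otherwise.

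By transitivity, every irreducible character of $Q^{\circ F}$ occurs in some $R_M^{Q^\circ}\lambda$ with $(S,\lambda)$ a datum. Thus
$$(S,\lambda)\mapsto\chi=\pm R_M^{Q^\circ}\lambda$$
is a $Q^F$-equivariant bijection from $Q^{\circ F}$-classes of data to $\operatorname{Irr}Q^{\circ F}$.

**Step 2: the other components.** Let $A\subset L^F$ be the stabilizer of $(S,\lambda)$. The stabilizer of χ is $\hat A=Q^{\circ F}A$. We show that χ and λ have the same Clifford obstruction in $H^2(A/M^F,\mathbb C^\times)$.

A generic cocharacter of $S$ defines a parabolic $MU$ of $Q^\circ$ normalized by $L$. The group $\{(g,a)\in\hat A\times A:ga^{-1}\in Q^\circ\}$ acts by $x\mapsto gxa^{-1}$ on
$$\{x\in Q^\circ:x^{-1}F(x)\in U\}.$$
Let $m_i$ be the multiplicity of $\chi\boxtimes\bar\lambda$ in $H^i_c$ of this variety. The multiplicity spaces are projective representations of $A/M^F$, whose common cohomology class is the quotient of the two obstructions. Taking determinants shows that each $m_i$ kills this class. Since $\sum(-1)^im_i=\pm1$, the class is trivial.

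Let $\operatorname{Irr}_S$ consist of the irreducible characters of $L^F$ lying over some λ for which $(S,\lambda)$ is a datum. Clifford theory and (∗) now give
$$\zeta_{Q^F}(s)=\sum_{S/Q^F}\frac{d_S^{-s}}{[N_{Q^F}(S):L^F]}\sum_{\psi\in\operatorname{Irr}_S}\psi(1)^{-s},\qquad d_S=[Q^F:L^F]_{p'}.\tag{1}$$
The denominators are bounded. The numbers $d_S$ are listed, and so are the $\psi(1)$, which are bounded multiples of the $\lambda(1)$.

**Step 3: multiplicities.** Let $W_S\subset W$ be the pointwise stabilizer of $S$, so that $Y(T)^{W_S}=Y(S)$. Put $i=[L:M]$ and $m=i|W_S|$.

The torus $M/[L,M]=T/[W_S,T]$ is central of index $i$ in $L/[L,M]$. The transfer $x\mapsto x^i$, followed by the $W_S$-norm, gives a homomorphism $\nu:L\to S$ over $\mathbb F_q$. On $Y(T)$ it is $m$ times the orthogonal projection onto $Y(S)_{\mathbb Q}$, for a $W$-invariant inner product.

The group $\operatorname{Irr}S^F$ acts on $\operatorname{Irr}L^F$ by $\psi\mapsto\psi\cdot(\eta\circ\nu)$, preserving degrees. Central characters show that stabilizers have exponent dividing $m$, hence bounded order.

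The set $\operatorname{Irr}_S$ meets boundedly many orbits. Indeed, if $S(T,\theta)=S$, the projection is also the average over $W_\theta$, so
$$\theta^m=(\theta|_{S^F})\circ\nu .$$
Since $T^F$ has bounded rank, there are boundedly many such θ up to twisting. Each accounts for boundedly many ψ.

Fix $\psi\in\operatorname{Irr}_S$ with label $(T,\theta)$. Its twist by η lies in $\operatorname{Irr}_S$ exactly when no element of $W\setminus W_S$ fixes $\theta\cdot(\eta\circ\nu)$. For a subset $E\subset W$, the η for which $E$ fixes this character form either the empty set or a coset of the dual of
$$\operatorname{coker}\bigl(F-1\mid Y(S)/Y_E\bigr),\qquad Y_E=\sum_{w\in E,\ j\ge0}\phi^j\nu(w-1)Y(T).$$
Here $F=q\phi$, with φ of finite order. Including the powers of φ is harmless, because φ acts on $Y(S)/(F-1)Y(S)$ as the scalar $q^{-1}$.

There are finitely many conjugacy classes of finite subgroups of $\mathrm{GL}_r(\mathbb Z)$. Applied to $\langle W,\phi\rangle$, this leaves finitely many possibilities for the φ-module $Y(S)/Y_E$. The order of the cokernel is $|\det(q\phi-1)|$ on the free quotient, times a bounded integer. It is therefore listed. By inclusion–exclusion, each orbit meets $\operatorname{Irr}_S$ in a listed number of characters. ∎

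Let $\mathfrak q=\operatorname{Lie}Q$. For $\delta\in\mathfrak q^*$, let $\operatorname{rk}\delta$ be the rank of the form $\delta([\cdot,\cdot])$. As $p$ is large, we may identify $\mathfrak q^*$ with $\mathfrak q$ equivariantly under $Q^\circ$.

**Lemma 2.2.** For $\sigma>0$,
$$\zeta_{Q^F}(\sigma)\asymp\sum_M q^{\dim Z(M)-\sigma(\dim Q-\dim M)/2}\asymp\sum_{\delta\in\mathfrak q^*(\mathbb F_q)}q^{-(1+\sigma/2)\operatorname{rk}\delta},$$
where $M$ runs over the rational classes of $F$-stable Levi subgroups of $Q^\circ$. The estimate also holds with the last sum restricted to semisimple δ.

*Proof.* Passing to $Q^\circ$ changes the left side by a bounded factor, so assume that $Q$ is connected. In (1) we then have $S=Z(M)^\circ$, $d_S\asymp q^{(\dim Q-\dim M)/2}$ and $|\operatorname{Irr}_S|\ll q^{\dim S}$. This gives the upper bound.

Conversely, given $M$, define ν for $S=Z(M)^\circ$. For $w\notin W_S$ we have $\nu(w-1)\ne0$. So the linear character $\eta\circ\nu$ lies in $\operatorname{Irr}_S$ for all but $O(q^{\dim S-1})$ of the η. This gives the lower bound.

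For the last sum, a geometric orbit containing a rational point δ has $\asymp q^{\operatorname{rk}\delta}$ rational points. The centralizer of the semisimple part of δ is an $F$-stable Levi subgroup $M$. Each $M$ accounts for $\asymp q^{\dim Z(M)}$ semisimple orbits, of dimension $\dim Q-\dim M$. Each semisimple orbit underlies boundedly many orbits, none of smaller dimension. ∎

### Definability

For any subgroup $X\subset\mathrm{GL}_n(\kappa)$, where κ has characteristic 0 or greater than $n$, put
$$\mathcal R(X)=\{h\in X:\operatorname{tr}(hg)=\operatorname{tr}(g)\text{ for all }g\in X\}.\tag{2}$$
This is the largest normal unipotent subgroup of $X$. Indeed, it is a normal subgroup whose elements satisfy $\operatorname{tr}h^j=n$ for all $j$. Conversely, a normal unipotent subgroup acts trivially on every composition factor of $\kappa^n$.

Consider the subgroups $H_a\subset\mathrm{GL}_n(\overline{\mathbb F}_q)$ cut out by polynomials of bounded degree, with coefficient tuple $a$ over $\mathbb F_q$. They have boundedly many components, so $U_a=\mathcal R(H_a)$ is the unipotent radical. Put $Q_a=H_a/U_a$.

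The *type* of $H_a$ consists of $\dim U_a$, the polynomial giving $|H_a^F|$, and the formal sum $\sum m_j(t)f_j(t)^{-s}$ giving $\zeta_{Q_a^F}$. There are finitely many types. For large $q$, we may take the $f_j$ distinct and all leading coefficients positive. The finite group $H_a^F$ then determines the type.

**Proposition 2.3.** The condition that $H_a$ has a given type is expressed by a ring formula in $a$, uniformly in finite fields of large characteristic.

*Proof.* Frobenius' formula gives
$$\#\Bigl\{(x_i,y_i)\in(H_a^F)^{2g}:\prod_i[x_i,y_i]\in U_a\Bigr\}=|U_a^F|^{2g}|Q_a^F|^{2g-1}\zeta_{Q_a^F}(2g-2).$$
By the Vandermonde determinant, finitely many of these counts, together with $|H_a^F|$ and $|U_a^F|$, distinguish the types. It therefore suffices to prove the following.

*Let $X\to\mathcal A$ be a constructible family over $\mathbb Z$. Suppose that in large characteristic $|X_a(\mathbb F_q)|$ always equals one of $P_1(q),\dots,P_r(q)$, where the $P_i\in\mathbb Q(t)$ are distinct. Then each condition $|X_a(\mathbb F_q)|=P_i(q)$ is ring-definable.*

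Stratify and discard finitely many characteristics. We may then assume that $\mathcal A$ is normal, integral and flat over $\mathbb Z$, and that the count is the Frobenius trace τ of a virtual lisse $l$-adic sheaf. Let $z$ be the character with Frobenius value $q$. Let $\mathcal G$ be the algebraic monodromy group of $z$ and all the sheaves involved.

By Chebotarev's theorem, each component $c$ of $\mathcal G$ satisfies an identity $\tau=P_{i(c)}(z)$. The map $z:c\to\mathbb G_m$ is onto, so $P_{i(c)}$ is a Laurent polynomial. Thus $\tau=\sum_j\tau_jz^j$, where the $\tau_j$ are rational-valued class functions on $\pi_0\mathcal G$. By linear independence of irreducible characters, the $\tau_j$ are virtual characters.

A rational-valued virtual character is constant on the generators of a cyclic subgroup. Hence $i(c)$ depends only on the conjugacy class of $\langle c\rangle$. For the Frobenius at $a$, this class is determined by which intermediate covers of the $\pi_0\mathcal G$-cover of $\mathcal A$ have a rational point over $a$. That is a first-order condition. ∎

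## 3. The radical chain

Fix an integral model of $G$ away from finitely many primes, with Lie algebra $\mathfrak g$. Let $K$ be one of three fields: $k_{\mathfrak p}$, its completed maximal unramified extension $\breve k_{\mathfrak p}$, or $\mathbb C((t))$. Let $O$ be its valuation ring, κ its residue field, and ϖ the uniformizer $p$ or $t$. Bars denote reduction modulo ϖ.

For $\omega\in\mathfrak g^*(K)/\mathfrak g^*(O)$, put
$$\mathfrak r(\omega)=\{x\in\mathfrak g(O):\omega([x,\mathfrak g(O)])\subset O\},\qquad \ell(\omega)=\operatorname{length}\bigl(\mathfrak g(O)/\mathfrak r(\omega)\bigr).$$
Since $\mathfrak g(O)$ is perfect, the pole order of ω is at most $\ell(\omega)$. For a lattice $\mathfrak n$, put $\mathfrak n^\perp=\{\xi\in\mathfrak g^*(K):\xi(\mathfrak n)\subset O\}$.

Start with $I_0=G(O)$. Let $N_j\subset G(O)$ and $\mathfrak n_j\subset\mathfrak g(O)$ be the preimages of $\mathcal R(\bar I_j)$ and $\log\mathcal R(\bar I_j)$. Set
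$$C_j=\{g\in I_j:g\omega-\omega\in\mathfrak n_j^\perp\},\qquad I_{j+1}=N_jC_j .$$
By (2), these sets are given by formulas independent of $K$.

We show below that each $\log\mathcal R(\bar I_j)$ is a Lie algebra. The $I_j$ decrease and the $N_j$ increase. If $N_{j+1}=N_j$, the chain is constant from $j+1$ on. Comparing dimensions shows that it is constant from $d$ on. Write $I,N,C,\mathfrak n$ for the final terms, and let $2e$ be the length of
$$\mathfrak n/\{x\in\mathfrak n:\omega([x,\mathfrak n])\subset O\}.$$
All elements of $\omega+\mathfrak n^\perp$ have the same chain and the same $e$.

**Proposition 3.1.** Let $K$ be $\mathbb C((t))$ or $\breve k_{\mathfrak p}$. Each $H_j=\bar I_j$ is an algebraic group defined by equations of bounded degree, and $\log\mathcal R(H_j)$ is the Lie algebra of its unipotent radical.

Put $H=\bar I$ and $U=\bar N$, with Lie algebras $\mathfrak h$ and $\mathfrak u$. Put $Q=H/U$ and $c=d-\dim H$. There is $\omega_0\in\omega+\mathfrak n^\perp$ with these properties.

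(a) $I=N\cdot\operatorname{Stab}_I(\omega_0)$.

(b) For $\delta\in(\mathfrak g(\kappa)/\mathfrak u)^*$ and $\omega'=\omega_0+\varpi^{-1}\delta$,
$$\ell(\omega')=2c+2e+\operatorname{rk}(\delta|_{\mathfrak q}),\qquad \mathfrak u+\overline{\mathfrak r(\omega')}=\{x\in\mathfrak h:\delta([x,\mathfrak h])=0\}.$$

*Proof.* First let $K=\mathbb C((t))$. Choose $m\ge1$ at least the pole order of ω, and work in the complex algebraic group $G(O/t^m)$. Taking residues makes ω a linear form on its Lie algebra $V$. Inductively, all groups in the chain are algebraic.

Let $\omega'\in\omega+\mathfrak n^\perp$, and give $V$ the alternating form $B(x,y)=\operatorname{Res}\omega'([x,y])$. In characteristic zero, stabilizers are smooth. So the Lie algebras $V_j$ of the $I_j$ satisfy
$$V_{j+1}=\mathfrak n_j+\{x\in V_j:B(x,\mathfrak n_j)=0\}.$$
In particular, $V_{j+1}$ contains its own orthogonal space in $V_j$. Linear algebra gives
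$$\operatorname{rk}B|_{V_j}=\operatorname{rk}B|_{V_{j+1}}+2\dim(V_j/V_{j+1}),$$
$$\mathfrak n_j+\operatorname{rad}B|_{V_j}=\mathfrak n_j+\operatorname{rad}B|_{V_{j+1}}.$$
Consequently $\ell(\omega')=2c+\operatorname{rk}B|_{V_d}$ and $\mathfrak n+\operatorname{rad}B=\mathfrak n+\operatorname{rad}B|_{V_d}$.

Choose a Levi decomposition $C=(C\cap N)\rtimes\Lambda$, so that $\Lambda\cong Q$. The reductive group Λ fixes a point $\omega_0$ of the affine space $\omega+\mathfrak n^\perp\subset V^*$. This proves (a).

The decomposition $V_d=\mathfrak n\oplus\operatorname{Lie}\Lambda$ is orthogonal for $B$. On the first summand $B$ has rank $2e$. On the second it equals $\delta([\cdot,\cdot])$. This proves (b).

By quantifier elimination [Pa], as ω varies the $H_j$ belong to a constructible family over $\mathbb C$. They therefore have equations of bounded degree. In such families, dimensions and Lie algebras are uniformly definable, so the proposition is a first-order statement. By Ax–Kochen–Ershov, every nonprincipal ultraproduct of the $\breve k_{\mathfrak p}$ is elementarily equivalent to $\mathbb C((t))$ over $k$. Hence the statement holds in almost all $\breve k_{\mathfrak p}$. ∎

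**Lemma 3.2.** If ω is defined over $k_{\mathfrak p}$, its chain over $k_{\mathfrak p}$ consists of the Frobenius-fixed points of its chain over $\breve k_{\mathfrak p}$. Moreover, some $k_{\mathfrak p}$-rational $\omega_0$ satisfies (b).

*Proof.* Work over $\breve k_{\mathfrak p}$ and induct on $j$. The group $(H_j/\mathcal R(H_j))^F$ has no nontrivial normal $p$-subgroup, so $\mathcal R(H_j^F)=\mathcal R(H_j)^F$. It remains to show that $(N_jC_j)^F=N_j^FC_j^F$. This follows if $y\mapsto y^{-1}F(y)$ is surjective on $N_j\cap C_j$.

For large $p$, the exponential is a bijection $\mathfrak n_j\to N_j$. For $x\in\mathfrak n_j$, the series $(e^{\operatorname{ad}x}-1)/\operatorname{ad}x$ is an automorphism of the module $\mathfrak n_j$. Hence
$$N_j\cap C_j=\exp\mathfrak s,\qquad \mathfrak s=\{x\in\mathfrak n_j:\omega([x,\mathfrak n_j])\subset O\}.$$
Let $\mathfrak s_i$ be the lower central series of $\mathfrak s$. Engel's theorem gives $\mathfrak s_{i+d}\subset p\mathfrak s_i$. The Campbell–Hausdorff terms of degree $r$ have denominators of valuation at most $(r-1)/(p-1)$. So for $p\ge d+2$, the group $\exp\mathfrak s_i/\exp\mathfrak s_{i+1}$ is the additive group $\mathfrak s_i/\mathfrak s_{i+1}$. The map $F-1$ is onto on each $F$-stable $O$-module $\mathfrak s_i$. Successive approximation proves the required surjectivity.

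The points satisfying (b) form an $F$-stable affine space over $\overline{\mathbb F}_q$, with direction $\{\delta:\delta([\mathfrak h,\mathfrak h])=0\}$. Such a space has a rational point. ∎

Now let $K=k_{\mathfrak p}$. The letters $H,U,Q$ still denote the algebraic groups. The sets
$$\Omega=G(O)\cdot(\omega+\mathfrak n^\perp)$$
partition $\mathfrak g^*(K)/\mathfrak g^*(O)$. We call them *packets*. The packet of 0 is $p^{-1}\mathfrak g^*(O)/\mathfrak g^*(O)$. On every other packet, the pole order is constant.

**Proposition 3.3.** There is a partition of $\operatorname{Irr}G(O)$ into sets $\Pi_\Omega$ indexed by the packets. With $\iota=[G(O):I]$, we have
$$\zeta_\Omega(s):=\sum_{\chi\in\Pi_\Omega}\chi(1)^{-s}=(\iota q^e)^{-s}\zeta_{Q^F}(s),\qquad |\Omega|=\iota\,q^{2e+d-\dim U}.\tag{3}$$
For $\sigma>0$,
$$\zeta_\Omega(\sigma)\asymp\sum_{\omega'\in\Omega}q^{-(1+\sigma/2)\ell(\omega')}.\tag{4}$$
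Estimate (4) remains true if the sum is restricted to conjugates of the $\omega_0+p^{-1}\delta$ with $\delta|_{\mathfrak q}$ semisimple.

*Proof.* An additive character of conductor $O$ identifies $\mathfrak g^*(K)/\mathfrak n_j^\perp$ with the Pontryagin dual of $\mathfrak n_j$. The orbit method holds for $N_j$ when $p$ is large ([GS]; see also [Av, §3.3]). It gives a bijection between coadjoint orbits $\mathcal O$ and irreducible characters, with
$$\theta(\exp x)=|\mathcal O|^{-1/2}\sum_{\xi\in\mathcal O}\xi(x).$$

Let $\theta_j\in\operatorname{Irr}N_j$ correspond to ω. Then $I_{j+1}$ is its stabilizer in $I_j$. The characters of $N_{j+1}$ over $\theta_j$ are those attached to the extensions of $\omega|_{\mathfrak n_j}$. Thus packets correspond to conjugacy classes of the sequences $(N_j,\theta_j)_j$ arising in repeated Clifford theory.

The set $\Pi_\Omega$ is obtained by inducing, bijectively, the irreducible characters of $I$ over $\theta=\theta_d$. We have $\theta(1)=q^e$. The packet is the disjoint union of $\iota q^{2e}$ conjugates of $\omega+\mathfrak n^\perp$, which gives $|\Omega|$.

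Since $N$ is pro-$p$, the obstruction to extending θ to $I$ has $p$-power order. But the Schur multiplier of $I/N=Q^F$ has order prime to $p$. To see this, let $D$ be the simply connected cover of $[Q^\circ,Q^\circ]$. For $p\ge5$, the group $D^F$ is perfect with trivial multiplier [St]. The map $D^F\to Q^F$ has central kernel of order prime to $p$, and its image has index prime to $p$. Therefore θ extends, and Gallagher's theorem gives (3).

Finally, $\iota\asymp q^c$, and each element of $\mathfrak q^*(\mathbb F_q)$ has $q^c$ extensions δ. By (b), the sum in (4) is
$$\asymp q^{-(c+e)\sigma}\sum_{\delta\in\mathfrak q^*(\mathbb F_q)}q^{-(1+\sigma/2)\operatorname{rk}\delta}.$$
Now apply Lemma 2.2. ∎

## 4. Proof of Theorem B

We use the following standard form of uniform integration.

**Fact 4.1.** Let $(\mathcal D_e)_{e\ge0}$ be a Denef–Pas definable family of subsets of $K^d$, each of finite measure for large $p$. There are finitely many ring formulas $V_i$ and integers such that, for large $p$,
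$$\sum_e\operatorname{vol}(\mathcal D_e)T^e=\sum_i|V_i(\mathbb F_q)|\,q^{a_i}T^{b_i}\prod_j(1-q^{a_{ij}}T^{b_{ij}})^{-1}.$$
Here $b_i,b_{ij}\ge0$, and $a_{ij}<0$ whenever $b_{ij}=0$. For a family defined over $\mathbb Q$, the same formula holds in $\mathbb Q_p$ and $\mathbb F_p((t))$.

Indeed, Pas's cell decomposition [Pa], applied to one variable at a time, writes the volume as a sum of powers of $q$ over a definable subset of $\kappa^r\times\mathbb Z^{r'}$. Quantifier elimination separates the two sorts. Each Presburger set is a finite disjoint union of translates of free monoids [Cl], and summing over these gives the formula.

By (3),
$$\zeta_{\mathfrak p}(s)=\sum_\omega \iota^{-1-s}q^{\dim U-d}\,\zeta_{Q^F}(s)\,q^{-(2+s)e}.$$
Partition the ω according to the types of $H$ and of $G_{\mathbb F_q}$. This partition is definable by Propositions 2.3 and 3.1 and Lemma 3.2: we ask for a tuple $a$ of the given type with $H_a(\mathbb F_q)=\bar I$.

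The function $e$ is definable using valuations of minors. Each value is taken by finitely many ω, since $\ell(\omega)\le2e+2d$. Counting cosets of $\mathfrak g^*(O)$ amounts to taking Haar measure. Apply Fact 4.1 to each piece, with $T=q^{-2-s}$.

Absorb the factors with $b_{ij}=0$ into $u_i$, and discard the terms present at only finitely many primes. We obtain a sum of terms of the shape in Theorem B. The rational functions $f_i$ take integer values, namely character degrees, at infinitely many $q$. They are therefore polynomials.

It remains to treat constant $f_i$. Characters in $\Pi_\Omega$ have degree $\gg q^{c+e}$. If $c=e=0$, then $\ell(\omega_0)=0$, so Ω is the zero packet and $\Pi_\Omega=\operatorname{Irr}G(\mathbb F_q)$. Nontrivial characters of $G(\mathbb F_q)$ have degree $\gg q$ [LS]. Hence every constant $f_i$ equals 1, and the constant coefficients of these terms sum to 1. Split them off using
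$$\prod_j(1-x_j)^{-1}=1+\sum_jx_j\prod_{j'\ge j}(1-x_{j'})^{-1}.$$
This proves Theorem B. ∎

## 5. Proof of Theorem A

### The Euler product

Finiteness of the congruence kernel implies that every representation ρ of Γ agrees, on a finite-index subgroup, with a rational representation $\rho'$ of $G(k\otimes_{\mathbb Q}\mathbb C)$ [LL, Theorem 3.3]. By Zariski density, $\rho'(\gamma)^{-1}\rho(\gamma)$ commutes with the image of $\rho'$. So the irreducible representations of Γ are, uniquely, tensor products of an irreducible rational representation and an irreducible representation of $\hat\Gamma$.

Some open normal subgroup of $\hat\Gamma$ meets the congruence kernel trivially. By strong approximation, for a large finite set Σ of primes we therefore have
$$\hat\Gamma=\Gamma_\Sigma\times\prod_{\mathfrak p\notin\Sigma}G(\mathcal O_{\mathfrak p}),$$
where $\Gamma_\Sigma$ is commensurable with a finite product of groups $G(\mathcal O_{\mathfrak p})$. Thus
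$$\zeta_\Gamma=\zeta_{G(\mathbb C)}^{[k:\mathbb Q]}\;\zeta_{\Gamma_\Sigma}\prod_{\mathfrak p\notin\Sigma}\zeta_{\mathfrak p}.\tag{5}$$

**Lemma 5.1.** There is $\alpha_0<\alpha$ such that every individual factor in (5) converges for $\Re s>\alpha_0$.

*Proof.* For any $\mathfrak p$, let $\|\omega\|$ be the maximum absolute value of the minors of the matrix $\omega([\cdot,\cdot])$, including the empty minor 1. For large $p$, this is $q^{\ell(\omega)}$. Put
$$J_{\mathfrak p}(\sigma)=\int_{\mathfrak g^*(k_{\mathfrak p})}\|\omega\|^{-1-\sigma/2}\,d\omega .$$
By the orbit method [Ja, AKOV1], the zeta function of a sufficiently deep principal congruence subgroup is a constant multiple of $J_{\mathfrak p}$. The abscissa is a commensurability invariant [LL]. So $J_{\mathfrak p}$ and $\zeta_{\mathfrak p}$ have the same abscissa for every $\mathfrak p$.

The nonempty minors embed $\mathfrak g^*$ as a closed subvariety of an affine space, since the matrix entries span all linear forms. Resolve its projective closure so that the boundary is a simple normal crossings divisor $\bigcup E_i$. Let $n_i>0$ be the multiplicity along $E_i$ of the hyperplane at infinity. Let $\rho_i$ be the pole order of $d\omega$ along $E_i$.

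In local coordinates, the integrand is $\asymp\prod|x_i|^{n_i(1+\sigma/2)-\rho_i}\,dx$. By compactness, every $J_{\mathfrak p}$ converges for
$$\sigma>\alpha_0:=\max_i\,2(\rho_i-1)/n_i-2 .$$
In particular $\alpha_0\ge0$. The abscissa of $\zeta_{G(\mathbb C)}$ is at most that of $\zeta_{\mathfrak p}$ [LL, Theorem 5.1 and Proposition 6.6].

It remains to prove $\alpha_0<\alpha$. Choose $i$ attaining the maximum, and put $m=d+1$. For a set of primes of positive density, the open stratum of $E_i$ has $\gg q^{d-1}$ rational points. Consider the ω reducing to this stratum with contact order $m$. By good reduction [De], they have measure $\gg q^{m(\rho_i-1)}$ and satisfy $\ell(\omega)=mn_i>d$. They therefore lie outside the zero packet. By (4),
$$\zeta_{\mathfrak p}(\sigma)-1\gg q^{-mn_i(\sigma-\alpha_0)/2}.$$
So the Euler product diverges at $\sigma=\alpha_0+2/(mn_i)$. ∎

### The singularity

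By [CDM] and [Ax], we may subdivide the terms in Theorem B so that the following holds. Up to finitely many primes, $V_i(\mathbb F_q)$ is nonempty exactly on a set $P_i$ defined by Frobenius classes in a finite extension of $k$. This set has rational density $\delta_i>0$. On it,
$$|V_i(\mathbb F_q)|u_i(q)=c_iq^{A_i}(1+O(q^{-1/2})),\qquad f_i(q)=r_iq^{B_i}(1+O(q^{-1})),$$
where $c_i,r_i\in\mathbb Q_{>0}$ and $B_i\ge1$.

All terms have nonnegative coefficients, so Lemma 5.1 gives $a_{ij}/b_{ij}\le\alpha_0<\alpha$. It follows that
$$\alpha=\max_i\,(A_i+1)/B_i .$$
Call $i$ *extremal* if it attains this maximum. For some small $\varepsilon>0$, locally uniformly on $\Re s>\alpha-\varepsilon$,
$$\zeta_{\mathfrak p}(s)=1+\sum_{i\text{ extremal},\ \mathfrak p\in P_i}c_ir_i^{-s}q^{-1-B_i(s-\alpha)}+O(q^{-1-\varepsilon}).\tag{6}$$
The same estimate shows:

(†) The nontrivial characters whose degree is not an extremal $f_i(q)$ contribute $o(1/q)$ to $\zeta_{\mathfrak p}(\alpha)$.

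Let $M_{\mathfrak p}(s)$ be the sum in (6). The product $\prod_{\mathfrak p}\zeta_{\mathfrak p}(s)e^{-M_{\mathfrak p}(s)}$ converges to a holomorphic function on $\Re s>\alpha-\varepsilon$, positive at α. Artin $L$-functions of nontrivial irreducible characters have neither zeros nor poles on $\Re z\ge1$, and the Dedekind zeta function has there only its simple pole. Hence
$$\sum_{\mathfrak p\in P_i}q^{-z}+\delta_i\log(z-1)$$
is holomorphic near $\Re z\ge1$. We conclude that
$$\zeta_\Gamma(s)=(s-\alpha)^{-\beta(s)}h(s),\qquad \beta(s)=\sum_{i\text{ extremal}}\delta_ic_ir_i^{-s},\tag{7}$$
with $h$ holomorphic near $\Re s\ge\alpha$ and $h(\alpha)>0$.

Continuation around α multiplies (7) by $e^{-2\pi i\beta(s)}$. This proves the criterion for meromorphy.

### The asymptotic formula

We use the Ikehara–Ingham–Delange theorem in the form of [Te, Chapter II.7]. Let $\sum a_nn^{-s}$ have nonnegative coefficients and converge for $\Re s>\alpha>0$. Let $b,C>0$, and put
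$$\Phi(z)=\frac1{\alpha+z}\sum a_nn^{-\alpha-z}-Cz^{-b}.$$
Suppose that, for every $T>0$,
$$\sigma^{b-1}\int_{-T}^T|\Phi(2\sigma+i\tau)-\Phi(\sigma+i\tau)|\,d\tau\to0\qquad(\sigma\downarrow0).$$
Then $\sum_{n\le x}a_n\sim C'x^\alpha(\log x)^{b-1}$, where $C'$ is $C$ divided by the gamma function at $b$.

Take $b=\beta(\alpha)$ and $C=h(\alpha)/\alpha$. By (7), $\Phi'(z)\ll|z|^{-b}(1+|\log|z||)$ on bounded subsets of $\Re z>0$. The displayed expression is therefore
$$\ll\sigma^b\log(1/\sigma)\int_{-T}^T|\sigma+i\tau|^{-b}d\tau\ll\sigma^{\min(b,1)}\log^2(1/\sigma),$$
which tends to 0. This proves Theorem A. ∎

## 6. Proof of Theorem C

Let $G=\mathrm{SL}_n$, and identify $\mathfrak g^*$ with $\mathfrak{sl}_n$ by the trace form. Then
$$\mathfrak r(X)=\{Y\in\mathfrak{sl}_n(O):[X,Y]\text{ is integral}\}.$$
Call $X$ *nil* if $\overline{\mathfrak r(X)}$ consists of nilpotent matrices. By Engel's theorem, this property is unchanged by unramified extension. We show that, for infinitely many $n$, only nil elements contribute to the main term.

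### A dimension estimate

Over $K=\mathbb C((t))$, let
$$\mathcal X_n(B)=\{X\in\mathfrak{sl}_n(K)/\mathfrak{sl}_n(O):\ell(X)=2B\}.$$
This is a constructible set defined over $\mathbb Q$, of dimension at most $2Bn^2$. So
$$a_n=\sup_{B\ge1}\frac{\dim\mathcal X_n(B)-2B+1}{B}$$
is finite.

**Lemma 6.1.** Suppose that $n\ge92$, that $a_n\ge1/15$, and that $r^{1/3}a_r\le n^{1/3}a_n$ for $2\le r<n$. Then for every $B\ge1$, the non-nil locus in $\mathcal X_n(B)$ has dimension less than $(2+a_n)B-1$.

*Proof.* For a matrix $Z$ over $K$, let $\lambda(Z)$ be the largest pole order of a minor, including the empty minor. It is the length of $(ZO^r+O^r)/O^r$, so it is subadditive. We use the same definition over finite extensions of $K$, with the extended valuation. Note that $\ell(X)=\lambda(\operatorname{ad}X)$ is the dimension of the $\mathrm{GL}_n(O)$-orbit of $X$.

Suppose that $X$ is not nil. The $O$-algebra $\{Y\in M_n(O):[X,Y]\text{ integral}\}$ contains an element whose reduction is traceless and not nilpotent. That reduction has two distinct eigenvalues, so Hensel's lemma gives a nontrivial idempotent in the algebra. Hence $X$ is conjugate to
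$$X_1\oplus X_2=(Y_1+n_2y)\oplus(Y_2-n_1y),$$
where $n_1+n_2=n$, $Y_i\in\mathcal X_{n_i}(B_i)$ and $y\in K/O$. Let $C$ be the value of λ on the operator $Z\mapsto X_1Z-ZX_2$. Then $B=B_1+B_2+C$.

Triangularize $X_2$ by an integral change of basis over a finite extension. The operator becomes block triangular, with $n_2$ diagonal blocks $X_1-x_j$. Therefore $C\ge\sum_j\lambda(X_1-x_j)$. Subadditivity gives $2B_1=\lambda(\operatorname{ad}X_1)\le2n_1\lambda(X_1-x_j)$ for each $j$. Using symmetry as well, we obtain
$$C\ge n_2B_1/n_1,\qquad C\ge n_1B_2/n_2.\tag{8}$$
In particular $C>0$.

Fix $Y_1,Y_2$ and $C$. The determinant of the operator is a polynomial in $y$ of degree $n_1n_2$, with unit leading coefficient. Its value has pole order at most $C$. Thus $y$ differs from one of its roots by an element of pole order at most $C/(n_1n_2)$. The possible $y\in K/O$ form a set of dimension at most $C/(n-1)$.

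The block-diagonal group has orbits of dimension $2B_1+2B_2$ on these matrices, while $\mathrm{GL}_n(O)$ has orbits of dimension $2B$. Let Δ be the dimension of the set of all conjugates, for fixed $n_i,B_i,C$. Then
$$\Delta-2B\le\sum_{i=1}^2\bigl(\dim\mathcal X_{n_i}(B_i)-2B_i\bigr)+\frac C{n-1}.$$
The $i$th summand is at most $a_{n_i}B_i-1$ if $B_i>0$, and is zero otherwise. If $B_1=B_2=0$, then $C\ge n_1n_2\ge n-1$. In all cases, omitting terms with $B_i=0$,
$$\Delta-2B+1\le a_{n_1}B_1+a_{n_2}B_2+\frac{2C}{n-1}.$$

By hypothesis,
$$a_{n_i}\le a_n(n/n_i)^{1/3}\le a_n\Bigl(1+\frac{n-n_i}{3n_i}\Bigr).$$
So (8) gives $a_{n_i}B_i\le a_nB_i+a_nC/3$. Since $2/(n-1)<1/45\le a_n/3$, we get $\Delta-2B+1<a_nB$. ∎

### Identifying the abscissa

Take $k=\mathbb Q$ and $n\ge92$. Recall that $\alpha\ge1/15$ [LL, Theorem 8.1].

We first dispose of the zero packet. A Levi subgroup $M$ of $\mathrm{SL}_n$ has codimension at least $n\dim Z(M)$. So the sums in Lemma 2.2 are $O(1)$ at $\sigma=2/n$. Nontrivial characters of $\mathrm{SL}_n(\mathbb F_p)$ have degree $\gg p^{n-1}$ [LS], and nonzero δ have rank at least $2(n-1)$. Hence, for $\sigma\ge1/15$, both sides of (4) for the zero packet are
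$$1+O\bigl(p^{-(n-1)(\sigma-2/n)}\bigr)=1+O(p^{-2}).$$

By Fact 4.1, for fixed $B$ and large $p$, the number of $X\in\mathfrak{sl}_n(\mathbb Q_p/\mathbb Z_p)$ with $\ell(X)=2B$ is $|\mathcal X_n(B)(\mathbb F_p)|$. The same holds after restricting the pole order or imposing the non-nil condition.

**We claim that $a_n=\alpha$.** For each $B$ with $\mathcal X_n(B)\neq\emptyset$, the Lang–Weil estimate and (4) give
$$p^{\dim\mathcal X_n(B)-(2+\sigma)B}\ll\zeta_p(\sigma)-1+p^{-2}$$
on a set of primes of positive density. The right side is summable for $\sigma>\alpha$. Thus $a_n\le\alpha$.

By Proposition 3.1(b) and (3), a packet of pole order greater than $m$ has character degrees $\gg p^{(m-d)/2}$. By (†), we may fix $m$ so that all these packets together contribute $o(1/p)$ to $\zeta_p(\alpha)$. Put
$$J_p^*=\sum_{X\ne0,\ \text{pole order}\le m}p^{-(1+\alpha/2)\ell(X)}.$$
Only boundedly many values of ℓ occur here. By (6) and (4), $J_p^*\gg1/p$ for infinitely many $p$. So $\dim\mathcal X_n(B)\ge(2+\alpha)B-1$ for some $B\ge 1$. This proves the claim.

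For each $B\geq1$, take the geometric components of dimension $(2+\alpha)B-1$ in the part of $\mathcal X_n(B)$ of pole order at most $m$. Together they form a nonempty finite set $\mathcal C$ with a Galois action. If $\mu(p)$ is the number of members fixed by Frobenius, Lang–Weil gives
$$pJ_p^*=\mu(p)+o(1).\tag{9}$$

The sequence $n^{1/3}a_n$ is unbounded, since $a_n\ge1/15$ for $n\ge92$. Hence infinitely many $n$ satisfy the hypotheses of Lemma 6.1. Fix such an $n$.

### The main term

Consider the nonzero packets of pole order at most $m$.

Suppose first that $\dim Q>0$. If $\delta|_{\mathfrak q}$ is semisimple, its centralizer contains the Lie algebra of a maximal torus of $Q$. By Proposition 3.1(b), the element $\omega_0+p^{-1}\delta$ is not nil. By Lemma 6.1 and the last assertion of Proposition 3.3, these packets contribute $o(1/p)$ both to $\zeta_p(\alpha)$ and to $J_p^*$.

Suppose now that $Q$ is finite. Work over $\breve{\mathbb Q}_p$, with $\omega_0$ as in Proposition 3.1. By (b), $\overline{\mathfrak r(\omega_0)}\subset\mathfrak u$. If γ fixes $\omega_0$, then $\gamma-\operatorname{tr}(\gamma)/n\in\mathfrak r(\omega_0)$. So $\bar\gamma$ is a scalar times a unipotent matrix. Since $|Q|<p$, part (a) shows that $Q$ is the centre $\boldsymbol\mu_n$.

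Put $g(p)=\gcd(n,p-1)$ and $B=c+e$. Every element of such a packet has $\ell=2B$. By (3), the packet has $(1+o(1))p^{2B}/g(p)$ elements. It gives $g(p)$ characters, each of degree
$$(1+o(1))\,p^B/g(p).\tag{10}$$
Its contribution to $\zeta_p(\alpha)$ is therefore $g(p)^{2+\alpha}+o(1)$ times its contribution to $J_p^*$. By (9),
$$p\bigl(\zeta_p(\alpha)-1\bigr)=g(p)^{2+\alpha}\mu(p)+o(1).\tag{11}$$

Let $E/\mathbb Q$ be a finite Galois extension that contains $k_n=\mathbb Q(e^{2\pi i/n})$ and splits $\mathcal C$. View $g$ and μ as class functions on $\operatorname{Gal}(E/\mathbb Q)$.

Let $k$ be any number field. The abscissa for $\mathrm{SL}_n(\mathcal O_k)$ is the same α [AKOV2, Theorem 1.1]. The unramified primes of degree one have density one, and their Euler factors are the $\zeta_p$.

*Proof of (1).* For $p$ splitting completely in $Ek$, we have $g(p)=n$ and $\mu(p)>0$. By (10) and (11), characters of degrees $(1+o(1))p^B/n$ contribute $\gg1/p$ to $\zeta_p(\alpha)$. By (†), applied over $k$, some extremal $r_i$ equals $1/n$. All coefficients in (7) are positive, so $\beta(s)$ is not constant. Theorem A gives (1).

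*Proof of (2).* By (6) and (7), $\beta(\alpha)$ is the mean of $q(\zeta_{\mathfrak p}(\alpha)-1)$ over the primes of $k$. Thus (11) and Chebotarev's theorem give
$$\beta_k(\alpha)=\text{the average of }g^{2+\alpha}\mu\text{ over }\operatorname{Gal}(Ek/k).$$
Let $r\ge1$ be the number of orbits of $\operatorname{Gal}(E/k_n)$ on $\mathcal C$. Then $\beta_{k_n}(\alpha)=n^{2+\alpha}r$. On every other coset of this normal subgroup, we have $g<n$. The average of μ on such a coset is the number of orbits it fixes, which is at most $r$. Hence $\beta_{\mathbb Q}(\alpha)<\beta_{k_n}(\alpha)$.

*Proof of (3).* Choose a prime $l$ unramified in $E$, and let $k'$ be generated by a root of $x^{\varphi(n)}+l$. This field is totally complex of degree $\varphi(n)$. It is linearly disjoint from $E$, by Eisenstein's criterion over $E$. Therefore
$$\beta_{k'}(\alpha)=\beta_{\mathbb Q}(\alpha)<\beta_{k_n}(\alpha).$$
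Both $\mathrm{SL}_n(\mathcal O_{k_n})$ and $\mathrm{SL}_n(\mathcal O_{k'})$ are irreducible lattices in $\mathrm{SL}_n(\mathbb C)^{\varphi(n)/2}$. Theorem A completes the proof. ∎
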